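\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Soliton resolution on Damek-Ricci spaces]
{Soliton resolution for generic nonlinear\\ Schr\"odinger equations on Damek-Ricci spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\di}{\,\mathrm{d}}

\begin{document}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=f(x,|u|^2)u$ on Damek-Ricci spaces and on $\R^n$, $n\ge3$. We show that, after a Baire generic smooth perturbation of $f$, every bounded H\"older continuous solution of finite mass which does not radiate is a standing wave. We then prove soliton resolution for these equations: every solution which stays bounded in $H^\sigma$, $\sigma>n/2$, splits asymptotically into a free wave and finitely many standing waves. No smallness, symmetry or spectral assumption is made. As an application, we obtain the resolution of all finite energy solutions of generic mass subcritical equations on the hyperbolic spaces $\mathbb H^2$, $\mathbb H^3$ and, with a remainder measured in $L^q$, on $\R^3$.
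\end{abstract}

\maketitle

\section{Introduction}

The description of large solutions at large times is a central problem in the theory of dispersive equations. Let us first review the Euclidean picture. Given a real function $f$, consider the nonlinear Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
\;i\,\partial_tu+\Delta u=f(x,|u|^2)\,u\\
\;u(0,x)=u_0(x)\,.
\end{cases}
\end{equation}
Free waves $e^{it\Delta}u_+$ spread out and decay. The nonlinear equation may also have \emph{standing waves} $e^{-i\omega t}\Phi(x)$, which do not decay. Their profiles, which we call \emph{solitons}, are the $L^2$ solutions of
$$
-\Delta\Phi+f(x,|\Phi|^2)\,\Phi=\omega\,\Phi\,,\qquad\omega\in\R\,.
$$
The \emph{soliton resolution conjecture} predicts that, generically, a bounded solution is asymptotically a sum of a free wave and of finitely many solitons (see \cite{So,T3}). In the formulation of Komech \cite{Ko}, it is the equation which is generic: for a generic equation whose only symmetry is phase invariance, all solutions should converge locally to the set of standing waves. The breathers of the cubic equation on the line show that exceptional equations exist.

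Soliton resolution is known for the integrable cubic equation \cite{BJM} and for some scaling critical models, such as the radial energy critical wave equation \cite{DKM,JL}. For \eqref{NLS} with a potential, it is known for small solutions under a nondegeneracy hypothesis, the Fermi golden rule \cite{CM,SW,TY}. For large solutions, Tao \cite{T1,T2} and Liu and Soffer \cite{LS} separated the free wave from a weakly bound part, and Tao \cite{T2} proved that for $n\ge5$ this part approaches a superposition of translates of elements of a compact set. The remaining difficulty is to show that the bound part consists of standing waves. This was done in \cite{KK} for a Klein-Gordon equation whose nonlinearity is concentrated at a point, and in \cite{Co} for solutions which are assumed to have compact time spectrum. To our knowledge, it has not been done for large solutions of any nonintegrable equation \eqref{NLS} which has solitons.

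Negative curvature improves dispersion. Anker and Pierfelice \cite{AP} and Ionescu and Staffilani \cite{IS} proved that on real hyperbolic spaces free waves decay like $|t|^{-3/2}$ in every dimension. Anker, Pierfelice and Vallarino \cite{APV} extended this estimate, and the resulting Strichartz estimates, to \emph{Damek-Ricci spaces}, a class of solvable Lie groups which contains the noncompact symmetric spaces of rank one. These estimates have been used to prove scattering for small data \cite{AP}, for defocusing equations \cite{BCS,IPS,IS,WY,ZZZ}, and for radial data below the ground state \cite{BD}. In all these cases no soliton survives. Our purpose is to treat solutions of arbitrary size when solitons are present.

Let $S$ be a Damek-Ricci space of dimension $n\ge2$, or $\R^n$ with $n\ge3$. We use the following two classes of real smooth functions on $S\times[0,\infty)$\,:
\begin{itemize}
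\item[(i)] the class $\mathcal F$ of \emph{nonlinearities} $f$ such that $f(\cdot,0)\in L^1(S)$ and $\nabla_x^j\partial_s^lf$ is bounded on $S\times[0,R]$ for all $j,l,R\ge0$;
\item[(ii)] the Fr\'echet space $\mathcal P$ of \emph{perturbations} $h$ such that $h(\cdot,0)=0$ and the seminorms $\sup(1+s)^k|\nabla_x^j\partial_s^lh|$ are all finite.
\end{itemize}
For instance $\mathcal F$ contains the cubic nonlinearities $\pm s$ and the saturated one $-s/(1+s)$, to which one may add any potential $V\in C_c^\infty(S)$.

Our main result (Theorems \ref{generic} and \ref{resolution}) is the following. \emph{For every $f_0\in\mathcal F$ there is a residual set of $h\in\mathcal P$ such that soliton resolution holds for $f=f_0+h$.} More precisely, let $u$ be a solution of \eqref{NLS} which is bounded on $[0,\infty)$ in $H^\sigma$ for some $\sigma>n/2$. If $n\le3$ and $\partial_sf_0$ is bounded, a bound in $H^1$ is enough. Then there is $u_+\in H^1$ such that \emph{every} sequence $t_k\to\infty$ has a subsequence along which
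\begin{equation}\label{dec}
u(t_k,x)=e^{it_k\Delta}u_+(x)+\sum_{j=1}^J\Phi_j\bigl((y_k^j)^{-1}x\bigr)+r_k(x)\,.
\end{equation}
Here $J$ is bounded in terms of $u$, the points $y^j_k\in S$ diverge from each other, and $\Phi_j$ is a soliton for the nonlinearity $\lim_kf(y_k^jx,s)$. The remainder tends to zero in $L^q$ for $2<q<6$. On Damek-Ricci spaces it also tends to zero in energy,
$$
\|\nabla r_k\|_2^2-\tfrac{Q^2}4\,\|r_k\|_2^2\longrightarrow0\,,
$$
where $Q^2/4$ is the bottom of the spectrum of $-\Delta$. On $\R^n$ with $n\ge5$ it tends to zero in $H^1$. The same holds for generic periodic equations and for generic spatially localized ones, and then the $\Phi_j$ are solitons of \eqref{NLS} itself. As an application, in Section \ref{appl} we describe \emph{all} finite energy solutions of generic mass subcritical equations on $\mathbb H^2$, $\mathbb H^3$ and $\R^3$.

The heart of the proof is a Liouville theorem, proved in Section \ref{nonrad}: for generic $f$, a solution which neither emits nor absorbs radiation is a standing wave. Such a solution is smooth in time. We add to $f$ a term $\la^{-m}\cos(\la^2s)$, supported in a very small ball around a point $z$. If $|u(t,z)|$ is not constant in time, this term acts as a point source oscillating at a frequency of order $\la^2$, which lies in the continuous spectrum. It emits a wave whose size is a fixed negative power of $\la$, and the smooth part of the equation cannot cancel it. No information on the linearized operator is needed, because its potential is negligible at high frequency.

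The principle that high harmonics force nonstationary bound states to radiate is due to Sigal \cite{Si} and underlies \cite{CM,KK,SW,TY}. The reduction to nonradiative solutions and the use of two opposite Duhamel formulas follow Tao \cite{T1,T2}. Our last step, from compact time spectrum to a single frequency, is a simple instance of the idea of \cite{Co,KK}.

Let us indicate the limits of the result. The perturbation depends on $x$, so that we say nothing about a prescribed equation such as the exact cubic one. We do not claim that the solitons in \eqref{dec} are independent of the sequence $t_k$. Finally, except on $\R^n$ with $n\ge5$, we do not exclude that $r_k$ carries some mass.

\section{Damek-Ricci spaces}

This section collects the geometric and linear facts that we need. We refer to \cite{ADY,APV} for the background.

A Damek-Ricci space is a semidirect product $S=N\rtimes\R^+$, where $N$ is a group of Heisenberg type, of homogeneous dimension $Q$, on which $\R^+$ acts by dilations. Real hyperbolic spaces are included. With its natural left invariant metric, $S$ is a Hadamard manifold, and the spectrum of $-\Delta$ is $[Q^2/4,\infty)$. From now on $S$ is either such a space or the group $\R^n$, $n\ge3$, for which $Q=0$. We denote by $d$ the distance and by $e$ the identity. All integrals over $S$ refer to the Riemannian measure, and $U(t)=e^{it\Delta}$.

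On radial functions, $\Delta=\partial_r^2+\mathsf a(r)\partial_r$, where $\mathsf a>0$ is bounded with all its derivatives on $[1,\infty)$. Let $\phi_\tau(r)$ be the spherical function, defined by $-\Delta\phi_\tau=\tau\phi_\tau$ and $\phi_\tau(0)=1$. The operator $b(-\Delta)$ has the kernel
\begin{equation}\label{spec}
\int_{Q^2/4}^\infty b(\tau)\,\phi_\tau(d(x,y))\,\varpi(\tau)\di\tau\,.
\end{equation}
On $\R^n$, $\varpi(\tau)$ is a multiple of $\tau^{(n-2)/2}$. On a Damek-Ricci space, $\varpi(\tau)\di\tau$ is a multiple of $|\mathbf c(\xi)|^{-2}\di\xi$, where $\tau=\xi^2+Q^2/4$, and $|\mathbf c(\xi)|^{-2}$ is a smooth even elliptic symbol of order $n-1$ with a double zero at the origin. In both cases $\varpi(\tau)\lesssim(1+\tau)^{(n-2)/2}$, and $\varpi$ is an elliptic symbol of order $(n-2)/2$ for large $\tau$. Moreover
\begin{equation}\label{sph}
|\phi_\tau|\le1\,,\qquad|\phi_\tau(r)-1|\le\sqrt\tau\,r\,,\qquad
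\lim_{\tau\to\infty}\,\sup_{r\ge r_0}|\phi_\tau(r)|=0\quad\forall r_0>0\,.
\end{equation}
Indeed $\phi_\tau^2+(\phi_\tau')^2/\tau$ is nonincreasing in $r$. As $\tau\to\infty$, its value at $r=R/\sqrt\tau$ converges to the corresponding quantity for a Bessel function, which is small when $R$ is large.

For $|t|\ge1$ and $\la\ge1$ we have the dispersive estimates
\begin{equation}\label{disp}
\begin{gathered}
\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}\,,\qquad\|U(t)\|_{L^{8/7}\to L^8}\lesssim|t|^{-9/8}\,,\\
\|U(t)\,e^{\Delta/\la^2}\|_{L^1\to L^8}\lesssim\la^{(n-2)/2}\,|t|^{-9/8}\,.
\end{gathered}
\end{equation}
On Damek-Ricci spaces they follow from \cite[Theorem 4.3]{APV}, which gives $\|U(t)\|_{L^{\tilde q'}\to L^q}\lesssim|t|^{-3/2}$ for all $q,\tilde q\in(2,\infty]$. On $\R^n$ the third one follows from the second, since $\|e^{\Delta/\la^2}\|_{L^1\to L^{8/7}}\lesssim\la^{n/8}$ and $n/8\le(n-2)/2$.

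If $i\partial_tv+\Delta v=G$ on an interval $I\ni t_0$ of bounded length and $2\le p\le2+4/n$, the Strichartz estimates (\cite[Theorem 4.4]{APV}, \cite{KT}) give
\begin{equation}\label{str}
\|v\|_{L^\infty(I;L^2)}+\|v\|_{L^p(I\times S)}\lesssim\|v(t_0)\|_2+\|G\|_{L^{p'}(I\times S)}\,.
\end{equation}
We also need the local smoothing effect (see \cite{CS,Do}) and a faster decay estimate.

\begin{lemma}\label{kato}
Let $I$ be a unit interval and $B$ a unit ball. If $N\ge1$ and $\varphi\in L^2$ has $(-\Delta)$-spectrum in $[N^2,\infty)$, then $\|U(t)\varphi\|_{L^2(I\times B)}\lesssim N^{-1/2}\|\varphi\|_2$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to the centre of $B$ and $a=(1+r^2)^{1/2}$. Then $|\nabla a|\le1$, $\Delta^2a$ is bounded, and $\nabla^2a\ge(1+r^2)^{-3/2}$ by Hessian comparison. For $w=U(t)\varphi$,
$$
\frac{\mathrm d}{\mathrm dt}\,\mathrm{Im}\int\bar w\,\nabla a\cdot\nabla w=2\int\nabla^2a(\nabla w,\nabla\bar w)-\frac12\int\Delta^2a\,|w|^2.
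$$
Hence $\|\chi\nabla w\|^2_{L^2(I\times S)}\lesssim\|\varphi\|_2\|\varphi\|_{H^1}$, where $\chi$ is a cutoff equal to $1$ on $B$. By dyadic summation we may assume that the spectrum of $\varphi$ lies in $[N^2,4N^2]$. Put $\tilde w=\Delta^{-1}w$ and integrate by parts. With norms in $L^2(I\times S)$, we get
$$
\|\chi w\|^2\lesssim\|\chi\nabla\tilde w\|\,\bigl(\|\chi\nabla w\|+\|w\|\bigr)\lesssim N^{-3/2}N^{1/2}\|\varphi\|_2^2\,.\qedhere
$$
\end{proof}

\begin{lemma}\label{fast}
Let $\mathsf H=-\Delta-Q^2/4$ if $S$ is a Damek-Ricci space, and $\mathsf H=1$ if $S=\R^n$, $n\ge5$. Then $\|\mathsf H\,U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-5/2}$ for $|t|\ge1$.
\end{lemma}

\begin{proof}
The Euclidean case is classical. In the other case the kernel is, up to a factor of constant modulus, $\int_\R e^{-it\xi^2}\xi^2\phi_\tau(r)|\mathbf c(\xi)|^{-2}\di\xi$. As a function of $\xi$, $\phi_\tau(r)$ is the Fourier transform of a positive measure on $[-r,r]$ of mass $O((1+r)e^{-Qr/2})$. Its $\xi$-derivatives are therefore bounded uniformly in $r$. The amplitude vanishes to order four at $\xi=0$, so a neighbourhood of this point contributes $O(|t|^{-5/2})$. Elsewhere each integration by parts gains a factor $|t\xi|^{-1}$.
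\end{proof}

\section{Space-time estimates}

In this section we estimate the retarded solution of $i\partial_tv+\Delta v=G$,
$$
\D G(t)=-i\int_{-\infty}^tU(t-t')\,G(t')\di t',
$$
for sources which do not decay in time. For a unit interval $I$ and $2\le p\le2+4/n$, set
\begin{align*}
\|v\|_{Y_p(I)}&=\|v\|_{(L^p+L^8)(I\times S)}\,,&\|G\|_{Y'_p(I)}&=\|G\|_{(L^{p'}\cap L^{8/7})(I\times S)}\,,\\
\|v\|_{\loc(I)}&=\sup_B\|v\|_{L^2(I\times B)}\,,&\|g\|_{M(I)}&=\int_S\|g(\cdot,x)\|_{L^2(I)}\di x\,,
\end{align*}
where $B$ runs over unit balls. When $I$ is omitted we take the supremum over all unit intervals. When $p$ is omitted, $p=2$.

The multiplier $b(i\partial_t)$ multiplies $e^{-it\tau}$ by $b(\tau)$. If $b\in C_c^\infty(\R)$, the operators $b(i\partial_t/\mu)$ commute with $\D$ and are bounded on these spaces uniformly in $\mu$. We denote by $\Pi_\mu$ such an operator, with $b$ even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letter $c$ stands for small positive exponents.

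\begin{lemma}\label{duh}
The following hold for $0<h\le1$ and $\mu\ge1$.
\begin{itemize}
\item[(i)] If $i\partial_tv+\Delta v=G$ on $I^*=I+[0,1]$, then
$$\|v(\cdot+h)-v\|_{\loc(I)}\lesssim h^c\bigl(\|v\|_{L^\infty(I^*;L^2)}+\|G\|_{L^{p'}(I^*\times S)}\bigr).$$
\item[(ii)] $\|\D G\|_{Y_p}+\sup_t\|\D G(t)\|_{L^2+L^8}\lesssim\|G\|_{Y'_p}$.
\item[(iii)] $\|\D G(\cdot+h)-\D G\|_{\loc}\lesssim h^c\|G\|_{Y'_p}$ and $\|(1-\Pi_\mu)\D G\|_{\loc}\lesssim\mu^{-c}\|G\|_{Y'_p}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a free wave of mass one, splitting at frequency $N$ and using Lemma \ref{kato} bounds the left side of (i) by $hN^2+N^{-1/2}$, hence by $h^{1/5}$. In general, normalize the sum of norms in (i) to be $1$ and divide $I$ into intervals $J$ of length $\ell\ge h$. On $J^*=J+[0,\ell]$, the function $v$ differs from a free wave by $O(\|G\|_{L^{p'}(J^*\times S)})$ in $L^\infty L^2$. Since $p'\le2$, the left side of (i) is $O(\ell^{1/2}+\ell^{-1/2}h^{1/5})$. We choose $\ell\asymp h^{1/5}$.

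By \eqref{disp}, the part of $G$ which is supported in $t'\le\inf I-T$, $T\ge1$, contributes $O(T^{-1/8}\|G\|_{Y'_p})$ to the norm of $\D G$ in $L^\infty(I^*;L^8)$. Taking $T=1$ and applying \eqref{str} to the other part gives (ii). For general $T$, the other part contributes $O(T\|G\|_{Y'_p})$ in $L^\infty(I^*;L^2)$. By (i), the first norm in (iii) is $O(T^{-1/8}+Th^c)\|G\|_{Y'_p}$, and we optimize in $T$. The second bound follows by integrating against the kernel of $\Pi_\mu$.
\end{proof}

To exploit the gain in (iii), we need potentials which live mostly on few balls.

\begin{definition}
Let $1/b=1-2/p$. A function $W(t,x)\ge0$ is $p$-concentrated if there is $C$ with the following property. For every unit interval $I$ and every $\kappa\in(0,1)$, there is a union $E$ of at most $C\kappa^{-C}$ unit balls such that
$$
W\le C\kappa^{-C}\mathbf 1_E+W'\quad\text{on }I\times S\,,\qquad\|W'\|_{(L^{4/3}\cap L^b)(I\times S)}\le C\kappa\,.
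$$
\end{definition}

This property is stable under sums, and the case $p=2$ implies the others.

\begin{lemma}\label{weight}
If $W$ is $p$-concentrated, there is $\theta\in(0,1)$ such that
\begin{equation}\label{W}
\|Wv\|_{Y'_p(I)}\lesssim\|v\|_{Y_p(I)}^{1-\theta}\,\|v\|_{\loc(I)}^\theta\lesssim\|v\|_{Y_p(I)}\,.
\end{equation}
The hypothesis is satisfied in the following cases:
\begin{itemize}
\item[(i)] $p=2$, and $W\in L^\infty_tL^1_x$ is bounded and uniformly H\"older continuous in $(t,x)$;
\item[(ii)] $n\le3$, $p=2+4/n$, and $W=|u|^2$ with $u\in L^\infty_tH^1_x\cap C_t^{1/2}L^2_x$.
\end{itemize}
\end{lemma}

\begin{proof}
By H\"older's inequality, $\|Wv\|_{Y'_p(I)}\lesssim\kappa\|v\|_{Y_p(I)}+\kappa^{-2C}\|v\|_{\loc(I)}$. Since $\|v\|_{\loc(I)}\lesssim\|v\|_{Y_p(I)}$, we get \eqref{W} by optimizing in $\kappa$.

In case (i) take $W'=W\mathbf 1_{\{W\le\kappa^4\}}$. Around each point where $W>\kappa^4$, the integral of $W$ over a unit space-time cylinder is bounded below by a power of $\kappa$. This bounds the number of balls.

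In case (ii), let $u^\delta$ be a spatial mollification of $u$ at scale $\delta$. Then $u-u^\delta$ is $O(\delta)$ in $L^2$ and bounded in $L^6$. Since $2b=n+2<6$, the function $|u-u^\delta|^2$ is $O(\delta^c)$ in $L^{4/3}\cap L^b$. The function $|u^\delta|^2$ is as in (i), with exponent $1/2$ and a H\"older norm which is polynomial in $1/\delta$. It remains to take for $\delta$ a power of $\kappa$.
\end{proof}

If the time spectrum of $G$ lies in $\{|\tau|\ge\mu\}$, then $G=(1-\Pi_{\mu/2})G$. Thus, for such $G$ and for $2$-concentrated $W$,
\begin{equation}\label{gain}
\|W\,\D G\|_{Y'}\lesssim\mu^{-c}\,\|G\|_{Y'}\,.
\end{equation}

We now turn to sources which may concentrate at points. Throughout the paper, $\la\ge1$ is large and $\Lambda=\la^{(n-2)/2}$.

\begin{lemma}\label{point}
Let $g\in Y'\cap M$ have time spectrum in $\{|\tau|\le C\la^2\}$. Then $\D g=v_1+v_2$, where $\|v_1\|_Y\lesssim\Lambda\|g\|_M$, $v_2\in Y'$ and $\|v_2\|_M\lesssim\la^{-2}\|g\|_M$.
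\end{lemma}

\begin{proof}
For $0\le a\le\la^{-2}$, put $g_a=e^{a\Delta}e^{a\,i\partial_t}g$. By the spectral assumption, $g_a\in Y'$ and $\|g_a\|_M\lesssim\|g\|_M$. Since $\partial_a\D g_a=(i\partial_t+\Delta)\D g_a=g_a$, we may take
$$
v_1=\D g_{\la^{-2}}\,,\qquad v_2=-\int_0^{\la^{-2}}g_a\di a\,.
$$
The bound for $v_2$ is clear. Write $v_1=\D e^{\Delta/\la^2}\tilde g$, where $\|\tilde g\|_M\lesssim\|g\|_M$. By the last estimate in \eqref{disp}, the times $t'\le t-1$ contribute $O(\Lambda\|g\|_M)$ to $\|v_1(t)\|_8$. For $q\in L^2(\R)$ with compact support, \eqref{spec} and Plancherel's formula give
$$
\Bigl\|\int U(-t')\,e^{\Delta/\la^2}\delta_y\,q(t')\di t'\Bigr\|_2^2
=\int\Bigl|\int e^{it'\tau}q(t')\di t'\Bigr|^2e^{-2\tau/\la^2}\varpi(\tau)\di\tau\lesssim\Lambda^2\|q\|_2^2\,.
$$
Take $q=\mathbf 1_{[t-1,t]}\,\tilde g(\cdot,y)$ and integrate in $y$. This shows that the remaining times contribute $O(\Lambda\|g\|_M)$ in $L^2$.
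\end{proof}

The last lemma provides the free waves with which we shall detect radiation.

\begin{lemma}\label{test}
Fix $\beta\in C_c^\infty(0,\infty)$. Let $z\in S$, let $\zeta_0$ be supported in $[-1,1]$ with $|\zeta_0|\lesssim1$, and put $\zeta=\beta(i\partial_t/\la^2)\zeta_0$. For large $\la$ there is a free wave $\psi(t)=U(t)\psi(0)$, with $\psi(0)\in L^2$ and time spectrum in $\la^2\operatorname{supp}\beta$, such that, for $I_j=[j,j+1]$,
\begin{itemize}
\item[(i)] $\|\psi\|_{Y(I_j)}\lesssim\Lambda^{-1}(1+|j|)^{-9/8}$ and $\|\psi\|_{\loc}\lesssim\Lambda^{-1}\la^{-1/2}$;
\item[(ii)] $\sup_x\|\psi(\cdot,x)\|_{L^2(I_j)}\lesssim(1+|j|)^{-3/2}$;
\item[(iii)] $\|\psi(\cdot,x)-\zeta\|_{L^2(\R)}\lesssim\la\,d(x,z)$;
\item[(iv)] $\sup_{d(x,z)\ge r_0}\|\psi(\cdot,x)\|_{L^2(\R)}\to0$ as $\la\to\infty$, for each $r_0>0$, uniformly in $\zeta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\zeta(t)=\int\hat\zeta(\tau)e^{-it\tau}\di\tau$ and set
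$$
\psi(t,x)=\int\hat\zeta(\tau)\,e^{-it\tau}\,\phi_\tau(d(x,z))\di\tau\,.
$$
By \eqref{spec}, $\psi$ is a free wave and $\|\psi(0)\|_2^2=\int|\hat\zeta|^2/\varpi\lesssim\Lambda^{-2}$. Lemma \ref{kato} gives the second bound in (i). Plancherel's formula in time and \eqref{sph} give (iii), (iv) and $\|\psi(\cdot,x)\|_{L^2(\R)}\lesssim1$.

It remains to prove the decay in $j$. Let $k=e^{\Delta/\la^2}\delta_z$. Then
$$
\psi(t)=\int U(t-t')\,k\;\tilde\zeta(t')\di t',\qquad\tilde\zeta=\Lambda^{-2}\,b_\la(i\partial_t/\la^2)\,\zeta_0\,,
$$
where $b_\la(\tau)=\Lambda^2e^\tau\beta(\tau)/(2\pi\varpi(\la^2\tau))$ is bounded in $C_c^\infty$. Hence $|\tilde\zeta|\lesssim\Lambda^{-2}$, and $\tilde\zeta(t')=O(|\la t'|^{-N})$ for $|t'|\ge2$ and all $N$. For $|t|\ge4$ we conclude by using \eqref{disp} where $|t-t'|\ge1$, and the bound $\|U(t-t')k\|_{L^2\cap L^\infty}\lesssim\la^n$ elsewhere.
\end{proof}

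\section{Nonradiative solutions}\label{nonrad}

Let $f\in\mathcal F$. We denote by $\hull(f)$ the closure of the set of translates $f(y\,\cdot,\cdot)$, $y\in S$, under locally uniform convergence. It is compact, and its elements belong to $\mathcal F$ with the same bounds as $f$. Put $V=f(\cdot,0)$ and $F(w)=f(x,|w|^2)w$. For $w$ in a bounded subset of $\mathbb C$,
\begin{equation}\label{F}
|D_wF|\lesssim|V|+|w|^2\,,\qquad|D_w^2F|\lesssim|w|\,,\qquad|D_w^kF|\lesssim1\quad\forall k\ge3\,.
\end{equation}
Solutions of \eqref{NLS} are continuous $L^2$-valued functions which satisfy Duhamel's formula.

\begin{definition}
For $A\ge1$, let $\mathcal N(f,A)$ be the set of solutions $u$ on $\R\times S$ such that
$$
\|u\|_{L^\infty(\R;L^2)}\le A\,,\qquad\|u\|_{C^{1/A}(\R\times S)}\le A\,,
$$
and $U(-t)u(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. We say that $f$ is rigid if, for all $f'\in\hull(f)$ and all $A$, every element of $\mathcal N(f',A)$ is a standing wave.
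\end{definition}

Here the H\"older norm includes the supremum norm, and $0$ counts as a standing wave. If $u\in\mathcal N(f,A)$, then $G=F(u)$ belongs to $L^\infty_t(L^1\cap L^\infty)$, and Duhamel's formula gives
\begin{equation}\label{NR}
u=\D G\,,\qquad\langle G,\psi\rangle:=\int_\R\int_SG\,\bar\psi=0
\end{equation}
for every $\psi$ as in Lemma \ref{test}. By \eqref{disp}, it also gives
\begin{equation}\label{NRq}
|\langle u(t),U(t)\varphi\rangle|\lesssim|t|^{-1/2}\|\varphi\|_1\qquad\forall\,|t|\ge1\quad\forall\varphi\in C_c^\infty(S)\,.
\end{equation}
Conversely, \eqref{NRq} and a bound on the mass imply that $U(-t)u(t)\rightharpoonup0$.

We first show that nonradiative solutions are smooth in time, in a form which is stable under rough perturbations of the equation.

\begin{lemma}\label{smooth}
Let $u$ satisfy the two bounds in the definition of $\mathcal N(f,A)$. Assume that $u=\D G$, where $G=F(u)+g$ and $\|g\|_{Y'}\lesssim\eps\le1$. Then, for all $N$ and all $\mu\ge1$,
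$$
\|(1-\Pi_\mu)G\|_{Y'}+\|u-\Pi_\mu u\|_Y\lesssim\mu^{-N}+\eps\,,\qquad\|u-\Pi_\mu u\|_\infty\lesssim(\mu^{-N}+\eps)^\gamma\,.
$$
The exponent $\gamma>0$ depends only on $A$ and $n$. The constants depend only on $N$, $A$ and the bounds for $f$ and $g/\eps$.
\end{lemma}

\begin{proof}
Let $b(\mu)=\|(1-\Pi_\mu)G\|_{Y'}$, which is bounded, and let $1\le\nu\le\mu$. The weight $|V|+|u|^2+|\Pi_\nu u|^2$ is $2$-concentrated, uniformly in $\nu$. Since $u-\Pi_\nu u=\D(1-\Pi_\nu)G$, we deduce from \eqref{F} and \eqref{gain} that
$$
\|F(u)-F(\Pi_\nu u)\|_{Y'}\lesssim\nu^{-c}\,b(\nu)\,.
$$
The functions $\nu^{-j}\partial_t^j\Pi_\nu u$ are bounded in $L_t^\infty(L^2\cap L^\infty)$. By \eqref{F} and the chain rule,
\begin{equation}\label{chain}
\|\partial_t^k[F(\Pi_\nu u)]\|_{L^\infty_t(L^1\cap L^\infty)}+\|\partial_t^k[D_wF(\Pi_\nu u)]\|_{L^\infty_t(L^1\cap L^\infty)}\lesssim\nu^k\qquad\forall k\ge0\,.
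\end{equation}
Therefore
$$
b(\mu)\le C_k\bigl(\nu^{-c}\,b(\nu)+(\nu/\mu)^k+\eps\bigr).
$$
Take $\nu=\mu^{1-\alpha}$, with $\alpha>0$ so small that $(1-\alpha)(N+c)>N$, and $k\ge N/\alpha$. Suppose that $b(\nu)\le K(\nu^{-N}+\eps)$, where $K\ge2C_k$. If $\mu$ exceeds a threshold $\mu_0$ which does not depend on $K$, then $b(\mu)\le K(\mu^{-N}+\eps)$. We choose $K$ so that this inequality holds on $[1,\mu_0]$, and it follows for all $\mu$ by induction.

Lemma \ref{duh} now bounds $u-\Pi_\mu u$ in $Y$, hence in the norm $\loc$. The last estimate follows by interpolation with the H\"older bound.
\end{proof}

We come to the main step. Put
$$
\osc(u,x)=\sup_{|t-t'|\le1}\,\bigl||u(t,x)|^2-|u(t',x)|^2\bigr|\,.
$$
Fix $A\ge1$ and $\delta\in(0,1)$. Choose smooth cutoffs with values in $[0,1]$: $\chi_0$ is equal to $1$ near $0$ and supported in $(-1,1)$, while $\chi_1\in C_c^\infty(0,\infty)$ is equal to $1$ on $[\delta/4,2A^2]$. For a uniformly separated set $Z\subset S$, define
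\begin{equation}\label{pert}
h_{\la,Z}(x,s)=\la^{-m}\sum_{z\in Z}\chi_0\bigl(\la^{3A}d(x,z)\bigr)\,\chi_1(s)\,\cos(\la^2s)\,.
\end{equation}

\begin{prop}\label{radiation}
Let $f\in\mathcal F$, $d_0>0$ and $m>6An/\gamma$. If $\la$ is large enough, then for every $d_0$-separated set $Z$, every $f'\in\hull(f)$ and every $u\in\mathcal N(f'+h_{\la,Z},A)$,
$$
\osc(u,z)\le\delta\qquad\forall z\in Z\,.
$$
\end{prop}

\begin{proof}
All estimates below are uniform in $Z$, $f'$ and $u$, and $o(\cdot)$ refers to $\la\to\infty$. Let $F$ and $V$ correspond to $f'$. Put $g=h_{\la,Z}(x,|u|^2)u$ and $G=F(u)+g$, so that \eqref{NR} holds. Set
$$
\eps=\la^{-m}\,,\qquad\eta=\eps\int_S\chi_0\bigl(\la^{3A}d(x,e)\bigr)\di x\asymp\eps\,\la^{-3An}\,.
$$
By the choice of $m$, $\eps^{1+\gamma/2}=o(\eta)$. We have $|g|\lesssim\eps|u|^3$. Moreover, by the mass and H\"older bounds, the set where $\chi_1(|u|^2)\ne0$ meets a bounded number of the balls in \eqref{pert} during any unit time interval. Hence
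\begin{equation}\label{g}
\|g\|_{Y'}\lesssim\eps\,,\qquad\|g\|_M\lesssim\eta\,.
\end{equation}
Let $u^\flat=\Pi_\la u$. Lemma \ref{smooth} with $N=m$ gives
\begin{equation}\label{flat}
\|(1-\Pi_\la)G\|_{Y'}+\|u-u^\flat\|_Y\lesssim\eps\,,\qquad\|u-u^\flat\|_\infty\lesssim\eps^\gamma=o(\la^{-2})\,.
\end{equation}
It also gives $\|u-\Pi_\mu u\|_\infty\lesssim\mu^{-\gamma m}$ for $\mu\le\la$. By Bernstein's inequality and dyadic summation, $\partial_tu^\flat$ and $\partial_t^2u^\flat$ are bounded uniformly in $\la$.

Assume that $\osc(u,z)>\delta$ for some $z\in Z$. We shall contradict \eqref{NR}.

\smallskip
\emph{Step 1. The perturbation radiates.} The function $\varrho(t)=|u^\flat(t,z)|^2$ is bounded in $C^2$ and varies by at least $3\delta/4$ on some unit interval. Thus there is a time, which we take to be $0$, at which $\varrho\ge\delta/2$ and $|\varrho'|\ge\delta/4$. For one choice of sign, we have $\varrho\ge\delta/4$ and $\pm\varrho'\ge\delta/8$ on an interval $[-\ell,\ell]\subset[-1,1]$, where $\ell$ does not depend on $\la$.

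Fix a nonzero function $\chi\ge0$ in $C_c^\infty(-\ell,\ell)$. Fix $\beta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\delta/8,C]$, where $C$ is a uniform bound for $|\varrho'|$. Let $\psi$ be the wave which Lemma \ref{test} associates with
$$
\zeta_0(t)=\chi(t)\,e^{\mp i\la^2\varrho(t)}\,u^\flat(t,z)\,.
$$
A Taylor expansion in the convolution which defines $\zeta$ gives $\zeta=\beta(\pm\varrho')\zeta_0+O(\la^{-2})=\zeta_0+O(\la^{-2})$. Since $\zeta=O(|\la t|^{-2})$ for $|t|\ge2$, we get $\|\zeta-\zeta_0\|_2=o(1)$.

Consider $\langle g,\psi\rangle$. By \eqref{g} and Lemma \ref{test} (ii), (iv), the balls centred at points of $Z\setminus\{z\}$ contribute $o(\eta)$. On the ball centred at $z$, the H\"older bound and \eqref{flat} give $u(t,x)=u^\flat(t,z)+o(\la^{-2})$. On the same ball, Lemma \ref{test} (ii), (iii) give $\sum_j\|\psi(\cdot,x)-\zeta_0\|_{L^2(I_j)}=o(1)$. Consequently
\begin{equation}\label{main}
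\langle g,\psi\rangle=\eta\int\chi\,\varrho\,\cos(\la^2\varrho)\,e^{\pm i\la^2\varrho}\di t+o(\eta)=\frac\eta2\int\chi\,\varrho\di t+o(\eta)\,,
\end{equation}
where the term containing $e^{\pm2i\la^2\varrho}$ has been integrated by parts.

\smallskip
\emph{Step 2. Linearization at frequency $\la^2$.} Let $L=D_wF(u^\flat)$. This is a real linear operator $Lv=L_1v+L_2\bar v$. Its coefficients are $O(W)$, where $W=|V|+|u^\flat|^2$ is $2$-concentrated. Write
$$
F(u)=F(u^\flat)+L(u-u^\flat)+R\,.
$$
By \eqref{F},
$$
|R|\lesssim\|u-u^\flat\|_\infty^{1/2}\,(|u|+|u^\flat|)^{3/2}\,|u-u^\flat|\,.
$$
The middle factor is bounded in $L^\infty_t(L^{4/3}\cap L^\infty)$, so that $\|R\|_{Y'}\lesssim\eps^{1+\gamma/2}=o(\eta)$.

Choose real even functions $\beta_1,\beta_2,\dots$ in $C_c^\infty(\R\setminus\{0\})$, with $\beta_1=1$ on $\operatorname{supp}\beta$ and $\beta_{j+1}=1$ near $\operatorname{supp}\beta_j$. Put $P_j=\beta_j(i\partial_t/\la^2)$. By \eqref{chain} with $\nu=\la$, $P_jF(u^\flat)$ is $O(\la^{-N})$ in $Y'$ for every $N$. The same is true of $P_jL(1-P_{j+1})(u-u^\flat)$. Indeed, by \eqref{chain}, we may replace $L_1,L_2$ by $\Pi_{\la^{3/2}}L_1,\Pi_{\la^{3/2}}L_2$ up to such an error, and the expression then vanishes because the time spectra are disjoint. Finally $P_{j+1}(u-u^\flat)=P_{j+1}u=\D P_{j+1}G$. Setting $T_j=P_jL\D$, we obtain
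\begin{equation}\label{rec}
P_jG=P_jg+T_j\,P_{j+1}G+E_j\,,\qquad\|E_j\|_{Y'}=o(\eta)\,.
\end{equation}

\smallskip
\emph{Step 3. The rest of the equation cannot cancel \eqref{main}.} The operators $T_j$ are bounded on $Y'$. By \eqref{gain}, $T_j$ has norm $O(\la^{-c})$ on the range of $P_{j+1}$, with $c$ independent of $j$. By \eqref{flat}, $\|P_jG\|_{Y'}\lesssim\eps$. Fix an integer $K>3An/c$ and iterate \eqref{rec} $K$ times:
\begin{equation}\label{born}
P_1G=P_1g+\sum_{j=1}^{K-1}T_1\cdots T_j\,P_{j+1}g+E\,,\qquad\|E\|_{Y'}=o(\eta)\,.
\end{equation}
We claim that each term of the sum has the form
$$
P_1(Lv+g')\,,\qquad\|v\|_Y\lesssim\Lambda\eta\,,\quad g'\in Y'\,,\quad\|g'\|_M\lesssim\la^{-2}\eta\,.
$$
Indeed, suppose that $\|v\|_Y\lesssim\Lambda\eta$, $g'\in Y'$ and merely $\|g'\|_M\lesssim\eta$. Decompose $\D P_{i+1}g'=v_1+v_2$ by Lemma \ref{point}. Then
$$
T_iP_{i+1}(Lv+g')=P_i\bigl(L(\D P_{i+1}Lv+v_1)+Lv_2\bigr).
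$$
By Lemma \ref{duh} and \eqref{W}, $\|\D P_{i+1}Lv+v_1\|_Y\lesssim\Lambda\eta$. Since $L$ has bounded coefficients, $\|Lv_2\|_M\lesssim\la^{-2}\eta$. The claim follows by induction, starting from $v=0$ and $g'=g$.

Now pair \eqref{born} with $\psi=P_1\psi$. By Lemma \ref{test} (i), (ii), $\langle E,\psi\rangle=o(\eta)$ and $\langle g',\psi\rangle=O(\la^{-2}\eta)$. Moreover
$$
|\langle Lv,\psi\rangle|\lesssim\eta\sum_{j\in\mathbb Z}\Lambda\,\|W\psi\|_{Y'(I_j)}=o(\eta)\,,
$$
because by \eqref{W} and Lemma \ref{test} (i) the general term is both $O((1+|j|)^{-9/8})$ and $O(\la^{-\theta/2})$. With \eqref{NR} and \eqref{main} this yields
$$
0=\langle G,\psi\rangle=\frac\eta2\int\chi\,\varrho\di t+o(\eta)\,.
$$
This is impossible for large $\la$, since $\int\chi\varrho\ge\frac\delta4\int\chi>0$.
\end{proof}

\begin{lemma}\label{modulus}
If $u\in\mathcal N(f,A)$ and $|u|$ does not depend on $t$, then $u$ is a standing wave.
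\end{lemma}

\begin{proof}
We have $G=V_uu$, where $V_u=f(x,|u|^2)$ does not depend on $t$ and is dominated by a $2$-concentrated weight. Thus $(1-\Pi_\mu)G=V_u\D(1-\Pi_\mu)G$. By \eqref{gain}, $(1-\Pi_\mu)G=0$ for large $\mu$, and so $u=\Pi_\mu u$.

For each $x$, the function $t\mapsto u(t,x)$ is therefore entire and of exponential type, and $u(t,x)\overline{u(\bar t,x)}$ is constant on $\mathbb C$. If $\Phi(x)=u(0,x)$ is not zero, this function has no zeros. By Hadamard's factorization theorem, $u(t,x)=\Phi(x)e^{-i\omega(x)t}$ with $\omega(x)$ real. If $\omega(x)\ne\omega(x')$, then $\sup_t|u(t,x)-u(t,x')|=|\Phi(x)|+|\Phi(x')|$. Since $u$ is uniformly continuous, $\omega$ is locally constant on $\{\Phi\ne0\}$.

Let $\omega_0$ be one of its values. The time average of $e^{i\omega_0t}u$ is $\Phi_0=\Phi\,\mathbf 1_{\{\omega=\omega_0\}}$, and it solves $(-\Delta+V_u)\Phi_0=\omega_0\Phi_0$. By unique continuation \cite{Ar}, $\Phi_0$ cannot vanish on an open set. Hence $\omega$ takes no other value.
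\end{proof}

We consider two closed subspaces of $\mathcal P$. If $\Gamma$ is a discrete cocompact group of isometries of $S$, $\mathcal P_\Gamma$ consists of the $\Gamma$-invariant perturbations. The space $\mathcal P_0$ consists of those which are \emph{localized}, that is, which tend to $0$ as $x\to\infty$, locally uniformly in $s$.

\begin{theorem}\label{generic}
Let $f_0\in\mathcal F$. The perturbations $h$ such that $f_0+h$ is rigid form a residual subset of $\mathcal P$, and of each $\mathcal P_\Gamma$. If $f_0$ is localized, they also form a residual subset of $\mathcal P_0$.
\end{theorem}

\begin{proof}
Let $\mathcal B_{A,\delta}$ be the set of $h\in\mathcal P$ for which there exist $f'\in\hull(f_0+h)$ and $u\in\mathcal N(f',A)$ with $\sup_x\osc(u,x)\ge3\delta$. If $h$ lies in none of these sets, for integers $A\ge1$ and $1/\delta\ge2$, then $f_0+h$ is rigid by Lemma \ref{modulus}. It suffices to show that $\mathcal B_{A,\delta}$ is closed and has empty interior.

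Let $h_k\in\mathcal B_{A,\delta}$ converge to $h$, and let $f'_k,u_k$ be as in the definition. After translations, $|u_k(\cdot,e)|^2$ varies by at least $3\delta-o(1)$ on $[0,1]$. Along a subsequence, $f_k'\to f'\in\hull(f_0+h)$ and $u_k\to u$ locally uniformly. The limit solves the equation with nonlinearity $f'$ and obeys the same bounds. It satisfies \eqref{NRq}, since the constant there is uniform in $k$. Thus $u\in\mathcal N(f',A)$ and $h\in\mathcal B_{A,\delta}$.

Next let $h\in\mathcal P$ and $f=f_0+h$. Choose $d_1\in(0,1)$ with $4A^2d_1^{1/A}\le\delta$, and a set $Z$ which is $d_1$-dense in $S$ and $d_0$-separated for some $d_0>0$. A basic neighbourhood of $h$ involves derivatives up to some finite order $k$. Fix $m>\max\{3Ak,6An/\gamma\}$. Then $h+h_{\la,Z}$ lies in this neighbourhood for large $\la$. Every element of $\hull(f+h_{\la,Z})$ has the form $f'+h_{\la,Z'}$, where $f'\in\hull(f)$ and $Z'$ is again $d_1$-dense and $d_0$-separated. For large $\la$, Proposition \ref{radiation} and the H\"older bound give $\sup_x\osc(u,x)\le2\delta$ for all $u\in\mathcal N(f'+h_{\la,Z'},A)$. Hence $h+h_{\la,Z}\notin\mathcal B_{A,\delta}$.

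For $\mathcal P_\Gamma$ we take for $Z$ a finite union of orbits. For $\mathcal P_0$, the hull of $f_0+h$ consists of its translates and of $0$, and $\mathcal N(0,A)=\{0\}$. We may thus define $\mathcal B_{A,\delta}$ using only $f'=f_0+h$ and the points $x$ with $d(x,e)\le1/\delta$. The same argument applies, with a finite set $Z$.
\end{proof}

\section{Soliton resolution on Damek-Ricci spaces}

In this section $f\in\mathcal F$ is rigid, and $u$ is a solution of \eqref{NLS} on $[0,\infty)$ which satisfies one of the following hypotheses:
\begin{itemize}
\item[(H1)] $u$ is bounded in $H^\sigma$ for some $\sigma>n/2$;
\item[(H2)] $n\le3$, $\partial_sf$ is bounded, and $u$ is bounded in $H^1$.
\end{itemize}
In both cases $F(u)$ is bounded in $L^1\cap L^2$, and $u\in L^\infty_tH^1_x\cap C^{1/2}_tL^2_x$. Under (H1), $u$ is bounded and uniformly H\"older continuous, by interpolation and Sobolev embedding. Under (H2), the first bound in \eqref{F} holds for all $w$. We set $p=2+4/n$.

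For $\varphi\in C_c^\infty(S)$, the derivative of $\langle u(t),U(t)\varphi\rangle$ is $O(t^{-3/2})$ by \eqref{disp}. Therefore $U(-t)u(t)$ converges weakly in $H^1$ to some $u_+$.

\begin{lemma}\label{limit}
Let $t_k\to\infty$ and $y_k\in S$. Along a subsequence, $f(y_k\,\cdot,\cdot)\to f'$, and $u(t_k+t,y_kx)$ converges in $C_{\loc}(\R;L^2_{\loc})$ to a standing wave $e^{-i\omega t}\Phi(x)$ for the nonlinearity $f'$. There is $c_0>0$, depending only on $u$ and $f$, such that $\|\Phi\|_2\ge c_0$ whenever $y_k\to\infty$ and $\Phi\ne0$.
\end{lemma}

\begin{proof}
By the theorems of Rellich and Ascoli, a subsequence converges to a solution $u'$ on $\R\times S$ of the limit equation, with the same bounds as $u$. Let $\varphi\in C_c^\infty(S)$ and $\varphi_k=\varphi(y_k^{-1}\cdot)$. The function $t\mapsto\langle u(t_k+t),U(t)\varphi_k\rangle$ has derivative $O(|t|^{-3/2}\|\varphi\|_1)$ for $|t|\ge1$. Its value at $-t_k$ is $\langle U(t_k)u_0,\varphi_k\rangle$, and its limit at $+\infty$ is $\langle U(t_k)u_+,\varphi_k\rangle$. Both tend to $0$ as $k\to\infty$, by \eqref{disp} and density. Hence $u'$ satisfies \eqref{NRq}, and $u'=\D G$ with $G=f'(x,|u'|^2)u'$.

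Under (H1), $u'$ is H\"older continuous. Let us prove this under (H2). For $0<h\le1$, let $v=u'(\cdot+h)-u'$ and $E=G(\cdot+h)-G$. Then $v=\D E$ and $|E|\le W|v|$, where $W$ is $p$-concentrated uniformly in $h$, by Lemma \ref{weight}. The average of $v$ over a time interval of length $\ell\le1$ is $O(h/\ell)$ in $L^2$, so that
\begin{equation}\label{avg}
\|v\|_{\loc(I)}\lesssim\sup_{0<h'\le\ell}\|v(\cdot+h')-v\|_{\loc(I)}+h/\ell\,.
\end{equation}
By \eqref{W} and Lemma \ref{duh}, the finite quantity $b=\|E\|_{Y'_p}$ satisfies $b\lesssim b^{1-\theta}(\ell^cb+h/\ell)^\theta$. Taking $\ell$ small we get $b\lesssim h$. By Lemma \ref{duh} (ii), $\partial_tu'$ is bounded in $L^2+L^8$. By the equation, $u'(t)$ is bounded in $H^2(B)$, uniformly over $t$ and over unit balls $B$. As $n\le3$, $u'$ is bounded and uniformly H\"older continuous.

In both cases $u'\in\mathcal N(f',A)$, with $A$ independent of the sequences. By rigidity, $u'=e^{-i\omega t}\Phi$. If $y_k\to\infty$, then $f'(\cdot,0)=0$, because $V$ is integrable and Lipschitz. Hence
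$$
\|u'\|_Y\lesssim\|G\|_{Y'}\lesssim\bigl\||\Phi|^2\bigr\|_{L^{4/3}\cap L^\infty}\|u'\|_Y\,.
$$
By the H\"older bound, the norm of $|\Phi|^2$ is small when $\|\Phi\|_2$ is small, and then $\Phi=0$.
\end{proof}

For $t\ge T\ge1$, define the truncated Duhamel integrals
$$
A^\pm_T(t)=u(t)-U(\mp T)\,u(t\pm T)=i\int_0^{\pm T}U(-t')\,F(u(t+t'))\di t'.
$$

\begin{lemma}\label{extra}
There is $\sigma'>1$ such that, for each $T$, $A_T^\pm(t)$ is bounded in $H^{\sigma'}$ uniformly in $t$.
\end{lemma}

\begin{proof}
Under (H1) take $\sigma'=\sigma$. Under (H2), let $v=u(\cdot+h)-u$ and $E=F(u(\cdot+h))-F(u)$. Then $\|v(t)\|_2\lesssim h^{1/2}$ and $|E|\le W|v|$, where $W$ is $p$-concentrated and bounded in $L^\infty_tL_x^{(n+2)/2}$. Applying \eqref{str} on short intervals, we get, for all unit intervals $I\subset[0,\infty)$,
$$
\|v\|_{L^p(I\times S)}+\|E\|_{L^{p'}(I\times S)}\lesssim h^{1/2}.
$$
Lemma \ref{duh} (i) and \eqref{avg} with $\ell=h^{1/4}$ give $\|v\|_{\loc(I)}\lesssim h^{1/2+c}$. Then \eqref{W} gives $\|E\|_{L^{p'}(I\times S)}\lesssim h^{1/2+c\theta}$. By a change of variable in the integral and by \eqref{str},
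$$
\|(U(h)-1)A^\pm_T(t)\|_2\le C_T\,\bigl(h^{1/2+c\theta}+h\bigr)\qquad\forall h\in(0,1]\,.
$$
The lemma follows from the spectral theorem, by averaging in $h$.
\end{proof}

\begin{theorem}\label{resolution}
Let $f\in\mathcal F$ be rigid and let $u$ satisfy {\rm(H1)} or {\rm(H2)}. There is an integer $J_0$ such that every sequence $t_k\to\infty$ has a subsequence along which
$$
u(t_k)=U(t_k)u_++\sum_{j=1}^J\Phi_j\bigl((y_k^j)^{-1}\,\cdot\,\bigr)+r_k\,.
$$
Here $0\le J\le J_0$, $d(y^i_k,y^j_k)\to\infty$ for $i\ne j$, and $\Phi_j\in H^1$ is a soliton for the nonlinearity $f_j=\lim_kf(y^j_k\,\cdot,\cdot)$. Moreover:
\begin{itemize}
\item[(i)] $r_k\to0$ in $L^q$, for $2<q\le\infty$ under {\rm(H1)} and for $2<q<6$ under {\rm(H2)};
\item[(ii)] if $S$ is a Damek-Ricci space, then $\|\nabla r_k\|_2^2-\frac{Q^2}4\|r_k\|_2^2\to0$;
\item[(iii)] if $S=\R^n$ with $n\ge5$, then $r_k\to0$ in $H^1$.
\end{itemize}
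\end{theorem}

\begin{proof}
We pass to subsequences freely, and write $\pi_k^j\varphi=\varphi((y_k^j)^{-1}\cdot)$. Suppose that $J\ge0$ sequences $y_k^j$ and standing waves $e^{-i\omega_jt}\Phi_j$ have been obtained from Lemma \ref{limit}, and set
$$
e_k(t)=u(t_k+t)-\sum_{j=1}^Je^{-i\omega_jt}\,\pi_k^j\Phi_j\,.
$$
If $\sup_B\|e_k(0)\|_{L^2(B)}$ does not tend to $0$, the centres of nearly maximizing unit balls diverge from all the $y_k^j$, and Lemma \ref{limit} gives a new nonzero soliton. We have $\sum_j\|\Phi_j\|_2^2\le\sup_t\|u(t)\|_2^2$, and all the sequences $y^j_k$ but at most one tend to infinity. The procedure therefore stops after at most $J_0$ steps, where $J_0$ depends only on $c_0$ and the mass.

When it stops, $\sup_B\|e_k(t)\|_{L^2(B)}\to0$ for every fixed $t$. Otherwise Lemma \ref{limit} would give, far from all the $y_k^j$, a standing wave which vanishes at time $0$ and not at time $t$. Summing the Gagliardo-Nirenberg inequality over unit balls shows that $e_k(t)\to0$ in $L^{2+4/n}$. By interpolation, $e_k(t)\to0$ in all the spaces $L^q$ of (i). The same is true of $U(t_k)u_+$, by \eqref{disp} and density. This proves (i).

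Let $\mathsf H$ be as in Lemma \ref{fast}, and consider the form $[v,w]=\langle\mathsf H^{1/2}v,\mathsf H^{1/2}w\rangle$ on $H^1$. We shall prove that $[r_k,r_k]\to0$. This is (ii), and it gives (iii) by interpolation with the bound in $H^\sigma$.

Put $w_k=u(t_k)-U(t_k)u_+$. Then $w_k$ is the weak limit in $H^1$ of $A^+_{T'}(t_k)$ as $T'\to\infty$. Also $w_k=A^-_{t_k}(t_k)+U(t_k)(u_0-u_+)$, and $U(-t_k)w_k\rightharpoonup0$. Hence
$$
[w_k,w_k]=\lim_{T'\to\infty}\,[A^+_{T'}(t_k),A^-_{t_k}(t_k)]+o(1)\,.
$$
Truncate both Duhamel integrals at length $T$. Since $F(u)$ is bounded in $L^1$, Lemma \ref{fast} bounds the error by a multiple of the integral of $(t'+t'')^{-5/2}$ over $\{t',t''\ge0,\ t'+t''\ge T\}$. Thus
\begin{equation}\label{dd}
[w_k,w_k]=[A^+_T(t_k),A^-_T(t_k)]+O(T^{-1/2})+o(1)\,.
\end{equation}
Let $A^\pm_{T,j}$ be the truncated Duhamel integrals, at time $0$, of the nonradiative solution $e^{-i\omega_jt}\Phi_j$. The same argument gives
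\begin{equation}\label{ddj}
[\Phi_j,\Phi_j]=[A^+_{T,j},A^-_{T,j}]+O(T^{-1/2})\,.
\end{equation}

For fixed $t$, the difference
$$
F(u(t_k+t))-\sum_je^{-i\omega_jt}\,\pi_k^j\bigl(f_j(\cdot,|\Phi_j|^2)\Phi_j\bigr)
$$
tends to $0$ in $L^1$. On balls of fixed radius around the $y^j_k$ this follows from local convergence. Outside large such balls, $u(t_k+t)$ is small in $L^3$, and $|F(u)|\lesssim|V||u|+|u|^3$. The difference is bounded in $L^1\cap L^2$, so it tends to $0$ in $L^{p'}([-T,T]\times S)$. By \eqref{str},
$$
A_T^\pm(t_k)-\sum_j\pi_k^jA^\pm_{T,j}\longrightarrow0
$$
in $L^2$. By Lemma \ref{extra}, the convergence holds in $H^1$.

Since the points $y^j_k$ diverge from each other, \eqref{dd} and \eqref{ddj} now give $[w_k,w_k]=\sum_j[\Phi_j,\Phi_j]+O(T^{-1/2})+o(1)$. On the other hand $(\pi_k^j)^{-1}r_k\rightharpoonup0$ in $H^1$ for each $j$, so that
$$
[w_k,w_k]=\sum_j\,[\Phi_j,\Phi_j]+[r_k,r_k]+o(1)\,.
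$$
We conclude by letting $k\to\infty$ and then $T\to\infty$.
\end{proof}

\section{An application: solutions of finite energy}\label{appl}

In low dimensions the conservation laws provide the bound required in Theorem \ref{resolution}. We obtain a statement in which nothing is assumed on the solution.

\begin{corollary}\label{all}
Let $S$ be $\mathbb H^2$, $\mathbb H^3$ or $\R^3$. Let $f_0\in\mathcal F$ be such that $\partial_sf_0$ and $\nabla_x\partial_sf_0$ are bounded, and
$$
f_0(x,s)\ge-C\,(1+s^\alpha)\qquad\text{for some }\alpha\in(0,2/n)\,.
$$
For a residual set of $h\in\mathcal P$ and for every $u_0\in H^1(S)$, the solution of \eqref{NLS} with $f=f_0+h$ is global and satisfies the conclusions of Theorem \ref{resolution}.
\end{corollary}

\begin{proof}
The function $f$ satisfies the same assumptions as $f_0$. The nonlinearity is at most cubic, hence energy subcritical. The usual local theory in $H^1$ applies, with conservation of the mass and of the energy
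$$
\int_S\Bigl(|\nabla u|^2+\int_0^{|u|^2}f(x,s)\di s\Bigr)\di x
$$
(see \cite{AP,Ca,IS}). By the Gagliardo-Nirenberg inequality, the energy is at least $\|\nabla u\|_2^2-C(1+\|\nabla u\|_2^{n\alpha})$, where $C$ depends on the mass. Since $n\alpha<2$, the solution is global and (H2) holds. It remains to apply Theorems \ref{generic} and \ref{resolution}.
\end{proof}

Examples are the focusing nonlinearities $f_0=-s/(1+s)$ and $f_0=1-(1+s)^\alpha$. Another one is the defocusing cubic nonlinearity $f_0=V(x)+s$, where $V\in C_c^\infty(S)$ may have any number of eigenvalues and a threshold resonance. Corollary \ref{all} also holds in $\mathcal P_\Gamma$, and in $\mathcal P_0$ if $f_0$ is localized. In these two classes no limit equation is needed.

\begin{corollary}
Let $f_0\in\mathcal F$ and $f=f_0+h$.
\begin{itemize}
\item[(i)] Suppose that $f_0$ is invariant under a discrete cocompact group $\Gamma$ of isometries. For a residual set of $h\in\mathcal P_\Gamma$, every solution satisfying {\rm(H1)} or {\rm(H2)} decomposes as in Theorem \ref{resolution}, and the sum consists of $\Gamma$-translates of solitons of \eqref{NLS}.
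\item[(ii)] Suppose that $f_0$ is localized. For a residual set of $h\in\mathcal P_0$, every solution satisfying {\rm(H1)} or {\rm(H2)} is attracted by the set $\Sigma$ of solitons of \eqref{NLS}, including $0$:
$$
\lim_{t\to\infty}\,\inf_{\Phi\in\Sigma}\,\|u(t)-e^{it\Delta}u_+-\Phi\|=0\,,
$$
for each of the norms in which $r_k\to0$ in Theorem \ref{resolution}.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{generic} we may assume that $f$ is rigid. In case (i), the translation by $y_k^j$ is the product of an element of $\Gamma$ and of an isometry which stays in a compact set. Along a subsequence the latter converges, and its limit can be absorbed into $\Phi_j$. In case (ii), the limit equation along a sequence $y^j_k\to\infty$ is the free equation, which has no nonzero soliton. Hence $J\le1$, and $y_k^1$ may be taken equal to $e$. Since this holds along a subsequence of every sequence $t_k\to\infty$, the limit follows.
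\end{proof}

\end{document}
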